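# Mapping class groups of genus one have the Haagerup property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of a torus with any number of punctures and boundary components acts properly by affine isometries on a Hilbert space. The proof uses unitary representations, built from Woronowicz's quantum dilogarithm, which deform the permutation action on integral laminations. We control their coefficients at infinity for generic values of the parameter, and we obtain almost invariant vectors from their classical limit.

## Introduction

The unitary representations of braid groups and mapping class groups remain poorly understood. The construction of Long and Moody [Lo], made functorial by Soulié [So], produces finite dimensional ones by deformation, and Birman and Brendle [BB, Open Problem 7] ask how much of the unitary theory is reached in this way. We address a more basic question about the supply of unitary representations: can the trivial representation be approximated by representations whose coefficients vanish at infinity?

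A countable group has the *Haagerup property* if the constant function $1$ is a pointwise limit of positive definite functions vanishing at infinity. Equivalently, it acts properly by affine isometries on a Hilbert space. The property passes to subgroups, and is unaffected by finite index and by finite kernels [CCJJV]. The question for braid groups is raised in [CCJJV, Chapter 7]. They are virtually iterated extensions of free groups, but extensions do not preserve the property. They are also not virtually special on four or more strands [WY], which closes the usual cubical route. Genus one presents a further difficulty: with $n\geq2$ punctures, the pure mapping class group surjects onto $\mathbb Z^{2n-2}\rtimes SL_2(\mathbb Z)$, a standard example of a group without the property.

**Theorem A** (Section 4.4). *The mapping class group of every orientable surface of finite type and genus one has the Haagerup property.*

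Passing to subgroups, this covers the braid groups of the torus and of the disc, and the mapping class groups of genus zero. It therefore also covers the hyperelliptic mapping class groups, including that of the closed surface of genus two.

For a finite index subgroup $\Gamma$ and $0<q<1$, we consider unitary representations $U_q$ on finitely many Hilbert spaces $\mathcal H_\sigma$. Theorem A follows from two properties of these representations.

**Theorem B** (Proposition 2.4 and Theorem 4.4).

1. *For every $\sigma$, the representations $U_q\otimes\overline{U_q}$ on $\mathcal H_\sigma\otimes\overline{\mathcal H_\sigma}$ have almost invariant vectors as $q\to1$.*
2. *Every sequence tending to infinity in $\Gamma$ has a subsequence $(g_k)$ such that, for some $\sigma$ and all but countably many $q$, the operators $U_q(g_k)$ tend weakly to $0$ on $\mathcal H_\sigma$.*

The construction of $U_q$ is not new. It is the quantization of Teichmüller space [CF, Ka1, FG2], carried out with the function of Woronowicz [Wo] which underlies the 3d index [DGG, GK]; see also [GKLP, GT]. We also borrow the study of a Dehn twist through a length operator [Ka2], the propagation of wave packets [He], the use of exponential weights in spectral theory [AC], and the shortening of curves by flips and twists [Be]. Our contribution is Theorem B.

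Section 1 describes how a sequence of mapping classes can tend to infinity. Section 2 introduces the representations and proves the first half of Theorem B. Section 3 studies Dehn twists. Section 4 proves the second half and deduces Theorem A.

**Notation.** Let $S$ be a torus with an odd number $n\geq3$ of punctures. Let $\tilde S\to S$ be the covering of degree $9$ given by multiplication by $3$. Curves are simple and essential, and subsurfaces are connected and essential. We use the covering for the following two properties.

- The two sides of a component of the preimage of a curve can be joined, in its complement, to distinct punctures.
- The boundary curves of a component $\tilde Y$ of the preimage of a subsurface can be joined, outside $\tilde Y$, to distinct punctures.

Let $\Gamma$ be a finite index subgroup of the pure mapping class group of $S$. We require its elements to act trivially on $H_1(S;\mathbb Z/3)$, and to have a pure lift acting trivially on $H_1(\tilde S;\mathbb Z/2)$. This lift is unique, and we denote it by the same letter. An element of $\Gamma$ which preserves a multicurve preserves its components and complementary regions [Iv], and also the components of its preimage. When we say that an element of $\Gamma$ is supported in a subsurface or is a multitwist, we require its lift to be supported in the preimage. This is a finite index condition.

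The letter $C$ denotes constants depending only on the objects fixed beforehand. We write $[a]_+=\max(a,0)$, and identify functions with multiplication operators.

## 1. Laminations and sequences of mapping classes

This section contains the topology needed later. Background on measured laminations can be found in [PH].

### 1.1. Coordinates

Fix a finite filling family $\beta$ of curves of $S$, and put $\|\mu\|=i(\mu,\beta)$, where $i$ is the intersection number. A *system* is a measured lamination without closed leaves, or a positive multiple of some $g\beta$. In the second case limits are taken curve by curve. If $a_k\to0$, any limit of $a_kg_k\beta$ is a measured lamination.

A pants decomposition $(c_j)$ gives Dehn–Thurston coordinates $(m_j,t_j)$, where $m_j=i(\cdot,c_j)$ and $t_j\geq0$ when $m_j=0$. The *elementary twist* $\tau_j$ adds $1$ to $t_j$, and the Dehn twist adds $m_j$. We use the standard estimates
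$$i(x,y)\geq|t_j(x)m_j(y)-t_j(y)m_j(x)|-Cm_j(x)m_j(y),\qquad |i(\tau_jx,y)-i(x,y)|\leq m_j(y).\tag{1}$$
They hold on $\tilde S$ as well, and $x$ may have leaves ending at punctures.

The *slope* $s_j(\mu)$ of a system is the ratio $t_j/m_j$ for any of its constituents which crosses $c_j$, and $0$ if there is none. By (1) it is well defined up to a bounded error, and
$$\|\mu\|\asymp\sum_jm_j(\mu)(1+|s_j(\mu)|).\tag{2}$$

**Definition 1.1.** A *piece* of a pair of measured laminations $(\mu^+,\mu^-)$ is the subsurface $Y$ filled by a connected component of $\mu^+\cup\mu^-$ containing a transverse crossing. We denote by $\mu_Y^\pm$ the parts of $\mu^\pm$ in this component, and put $|x|_Y=i(x,\mu_Y^+)+i(x,\mu_Y^-)$.

**Lemma 1.2.** *For a curve $d$ in $Y$ or in $\partial Y$, we have $i(x,d)\leq C|x|_Y$. If $\mu_k^\pm\to\mu^\pm$, there are $\epsilon_k\to0$ such that, for all $x$,*
$$i(x,\mu_k^\pm)\geq i(x,\mu_Y^\pm)-\epsilon_k|x|_Y.$$

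*Proof.* Restrict laminations to $Y$, allowing arcs to slide along $\partial Y$ and discarding boundary parallel leaves. Restriction is continuous, since it forgets some Dehn–Thurston coordinates. The intersection number of two restrictions is continuous, by doubling. It is at most the original intersection number, with equality if one lamination lies in $Y$. Finally, restrictions form a cone with compact base, on which $|\cdot|_Y$ is positive. Both assertions follow by compactness. ∎

### 1.2. Shortening

**Lemma 1.3.** *Let systems $\mu_k$ converge to a measured lamination $\mu$, and let $\mu'$ be $\mu$ with its closed leaves removed.*

1. *Each component of $\mu'$ can be made arbitrarily short by elements of $\Gamma$ supported in the subsurface it fills.*
2. *There are multitwists $f_k\in\Gamma$ along the closed leaves $c_j$ of $\mu$, with exponents $M_j$ satisfying $|M_j|m_j(\mu_k)\leq C\|\mu_k\|$, such that $\limsup\|f_k\mu_k\|\leq C\|\mu'\|$. Here $C$ depends only on the closed leaves.*

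*Proof.* When we repeatedly split a train track along a minimal non-closed lamination, the weights tend to $0$. There are finitely many tracks modulo any finite index subgroup of the mapping class group of the subsurface. This proves the first assertion. For the second, complete the closed leaves to a pants decomposition, twist until their slopes are bounded, and use (2). ∎

**Corollary 1.4.** *Fix a nonempty multicurve $c$. For every $g\in\Gamma$, some $f\in\Gamma$ preserving $c$ satisfies $\|fg\beta\|\leq C\,i(g\beta,c)$.*

*Proof.* Choose $f$ minimizing the left-hand side. If the ratio were unbounded, a sequence of normalized systems would converge to a lamination which does not cross $c$. Lemma 1.3 would contradict minimality. ∎

### 1.3. A dichotomy

For two systems crossing the pants curve $c_1$, put
$$\vartheta(\mu^+,\mu^-)=\frac1{|s_1(\mu^+)-s_1(\mu^-)|}\sum_\pm\sum_j\frac{m_j(\mu^\pm)}{m_1(\mu^\pm)}.$$

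**Proposition 1.5.** *Let $\lambda\neq0$ be a measured lamination without closed leaves. One of the following holds.*

(a) *For some pants decomposition and some $h_k\in\Gamma$, we have $\vartheta(h_k\lambda,h_k\beta)\to0$.*

(b) *For some $\omega_k\to\infty$ and $h_k\in\Gamma$, the pairs $(\mu_k^+,\mu_k^-)=(\omega_kh_k\lambda,\omega_k^{-1}h_k\beta)$ converge to a pair $(\mu^+,\mu^-)$ having a piece $Y$ with the following property. There are $f_l\in\Gamma$ ($l\in\mathbb Z$) supported in $Y$, with $f_0=1$ and with the $f_{l+1}f_l^{-1}$ in a finite set, such that $\|f_{\pm l}\mu_Y^\pm\|\leq Ce^{-l}$ for $l\geq0$.*

*Proof.* For $\omega\geq1$, put $D(\omega)=\min_{h\in\Gamma}(\omega\|h\lambda\|+\omega^{-1}\|h\beta\|)$.

Suppose that $D$ is unbounded. Divide minimizing pairs by $D(\omega)\to\infty$, and extract a convergent sequence $(\mu_k^+,\mu_k^-)$. The two limits do not cross, so their sum is a lamination. By minimality and Lemma 1.3 it is a multicurve. Complete it to a pants decomposition, so that all $m_j(\mu_k^\pm)\to0$. For each $j$, twist until the system with larger $m_j$ has bounded slope. Minimality and (2) give an index, say $j=1$, for which
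$$\min_\pm m_1(\mu_k^\pm)\cdot|s_1(\mu_k^+)-s_1(\mu_k^-)|\geq1/C$$
along a subsequence. This implies (a).

Suppose that $D$ is bounded. Let $\mathcal L$ be the set of all limits of sequences $(\omega_kh_k\lambda,\omega_k^{-1}h_k\beta)$ with $\omega_k\to\infty$. It is closed and nonempty, and its elements have intersection number $i(\lambda,\beta)>0$. Choose $(\mu^+,\mu^-)\in\mathcal L$ with a piece $Y$ of least possible complexity.

For each $l$, choose $f_{k,l}\in\Gamma$ minimizing $e^l\|f_{k,l}\mu_k^+\|+e^{-l}\|f_{k,l}\mu_k^-\|$. By Lemma 1.2, the $f_{k,l}$ send each curve of $Y$ to curves of bounded norm as $k\to\infty$. Along a subsequence they therefore agree on $Y$, up to boundary twists, with a fixed $f_l$. Passing to the limit gives a bounded family of elements of $\mathcal L$, indexed by $l$, with pieces $f_lY$ filled by
$$P_l=(e^lf_l\mu_Y^+,\ e^{-l}f_l\mu_Y^-).$$

Take any sequence of indices $l$ along which these elements and the $P_l$ converge. The intersection number of $P_l$ is a positive constant, so $\lim P_l$ has a crossing in some piece $Y'$ of the limit in $\mathcal L$. Lemma 1.2 applied to $x=\partial(f_lY)$ shows that eventually $Y'\subset f_lY$. The choice of $Y$ forces equality, and then $\lim P_l$ fills $Y'$.

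Thus there are only finitely many $f_lY$. Multiplying by finitely many fixed elements and discarding factors supported outside $Y$, we may assume that $f_l\in\Gamma$ is supported in $Y$, and that the $P_l$ lie in a compact set of pairs filling $Y$. The increments $f_{l+1}f_l^{-1}$ then lie in a finite set modulo boundary twists. Correcting the $f_l$ by boundary twists gives (b). ∎

## 2. The representations $U_q$

We first define the representations by means of flips, and then study their classical limit.

### 2.1. Quantized flips

Let $\mathcal X$ be the set of integral laminations of $\tilde S$ with at most one end spiralling into each puncture, in a fixed direction. We recall their description from [FST, FT, FG1], using the conventions of [FST, FT] for self-folded triangles.

An ideal triangulation $\Delta$ with edge set $E$ has a skew-symmetric exchange matrix $\varepsilon$, with rows $b_e=(\varepsilon_{ef})_f$. Shear coordinates identify $\mathcal X$ with the set of $x\in\mathbb Z^E$ on which certain linear forms, the *fluxes* at the punctures, take values in $\{0,1\}$. The flip of $e$ changes coordinates by $x\mapsto x+[x_e]_+b_e$, followed by the linear map
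$$\mathrm{Lin}_e:\qquad x_e\mapsto-x_e,\qquad x_f\mapsto x_f+[\varepsilon_{fe}]_+x_e\quad(f\neq e).$$

The trace along a curve $c$ is a Laurent polynomial in the square roots of the cross-ratio coordinates, and $i(x,c)=2\max_\gamma\gamma(x)$, where $\gamma$ runs over its exponents. In particular, $i(\cdot,\mu)$ is Lipschitz in shear coordinates, with constant at most $C$ times the length of $\mu$. The functions $m_j$ and $|t_j|$ are also Lipschitz.

Intersection modulo $2$ divides $\mathcal X$ into nonempty subsets $\mathcal X_\sigma$, for $\sigma\in H^1(\tilde S;\mathbb Z/2)$. They are preserved by $\Gamma$ and by the translations $S_e:x\mapsto x+b_e$. We put $\mathcal H_\sigma=\ell^2(\mathcal X_\sigma)$.

For $|q|<1$ and $a\in\mathbb Z$, let
$$\varphi_a(z)=\prod_{k\geq0}\frac{1+q^{2k+1-a}z}{1+q^{2k+1-a}z^{-1}}=z^{[a]_+}\varphi_{-|a|}(z)=\sum_jI(a,j)z^{-j}\qquad(|z|=1).$$
We attach to the flip of $e$ the operator $\kappa=\varphi_{-|x_e|}(S_e)$ on $\ell^2(\mathcal X)$. It is unitary for real $q$ and equals $1$ at $q=0$. Written from the old coordinates to the new ones, it is $\mathrm{Lin}_e\circ\varphi_e$, where $\varphi_e=\varphi_{x_e}(S_e)$.

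**Proposition 2.1.** *The product $J(\Delta',\Delta)$ of these operators along a path of flips from $\Delta$ to $\Delta'$ does not depend on the path.*

*Proof.* A flip and its inverse cancel, since $\varphi_a(z^{-1})=\varphi_a(z)^{-1}$. The remaining relations are generated by squares and pentagons [FST, Section 3]. For a square, $\varepsilon_{ef}=0$ and the operators commute. For a pentagon, with $\varepsilon_{ef}=1$, the linear parts along the paths $e,f$ and $f,e,f$ agree. The relation then reads
$$\varphi_f\varphi_e=\varphi_e\,\varphi_{x_e+x_f}(S_eS_f)\,\varphi_f.$$
On matrix entries, this is the pentagon identity of [GK, Section 2.3]:
$$I(a,j)I(b-j,k)=\sum_lI(b,k-l)\,I(a+b+k-l,l)\,I(a+k,j-l).\qquad∎$$

Fix a base triangulation $\Delta_0$, and let $V$ be the permutation action on $\ell^2(\mathcal X)$. Then
$$U_q(g)=J(\Delta_0,g\Delta_0)V(g)$$
is a representation of the pure mapping class group of $\tilde S$. Changing $\Delta_0$ conjugates it by an operator $J$. We often omit $q$, which lies in $(0,1)$ unless stated otherwise.

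**Lemma 2.2.** *For fixed $g$ and $J$, the operators $U_q(g)$ and $J$ are holomorphic in $q$. For bounded Lipschitz functions $F$, and locally uniformly in $|q|<1$,*
$$\|[J,F]\|\leq C\operatorname{Lip}F,\qquad\|U(g)FU(g)^{-1}-F\circ g^{-1}\|\leq C\operatorname{Lip}F.$$

*Proof.* For $|q|<\rho<1$, Cauchy's estimates give
$$|(\kappa^{\pm1}-1)(x+jb_e,x)|\leq C\rho^{|j|+|x_e|}.\tag{3}$$
Sum over $j$. ∎

Let $\gamma\in(\frac12\mathbb Z)^E$ be such that $\sum\gamma_fb_f$ is integral. Define $X_\gamma$ as multiplication by $q^{-\gamma(x)}$ followed by translation by this vector. If $\gamma(b_e)=0$, it commutes with $\varphi_e$. The identities
$$(1+q^{-a}z)\varphi_{a-1}(z)=\varphi_a(z/q),\qquad\varphi_{a+1}(z)=(1+q^{-a}z)\varphi_a(qz),$$
expanded in $|z|>1$, give the following equalities of matrices:
$$\begin{aligned}\varphi_e(X_\gamma+X_{\gamma+e})&=X_\gamma\varphi_e&&\text{if }\gamma(b_e)=1,\\ \varphi_eX_\gamma&=(X_\gamma+X_{\gamma+e})\varphi_e&&\text{if }\gamma(b_e)=-1.\end{aligned}\tag{4}$$
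These are exactly the rules by which the corresponding monomials in the cross-ratios transform.

### 2.2. Almost invariant vectors

Consider the $PGL_2(\mathbb C)$ local system on the closed torus underlying $\tilde S$ whose two generators act by $y\mapsto-y$ and $y\mapsto1/y$. Choose a generic point of $\mathbb P^1$ in the fibre at each puncture. For a diagonal $y_1y_3$ of a quadrilateral, the cross-ratio coordinate [FG1] is
$$Z_e=\frac{(y_1-y_2)(y_3-y_4)}{(y_2-y_3)(y_1-y_4)}.$$
A flip replaces $Z_f$ by $Z_f(1+Z_e)^{\varepsilon_{ef}}$ and then applies the monomial version of $\mathrm{Lin}_e$.

Call a triangulation *straight* if its edges are segments for some flat structure on the torus. Any two straight triangulations are joined by flips through straight ones, as one sees by passing through Delaunay triangulations. A straight edge from a puncture to itself is a primitive lattice vector, so the points of $\mathbb P^1$ at its two ends are distinct. Hence all $Z_e$ are finite and nonzero. The cross-ratio of a flipped edge is a nonconstant rational function of the chosen points, and so is not real for a generic choice.

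Take for $\Delta_0$ a straight triangulation obtained from a one-vertex triangulation by repeatedly subdividing a triangle into three.

**Lemma 2.3.** *We have $\prod Z_e^{k_e}=1$ for all $k\in\mathbb Z^E\cap\ker\varepsilon$. A finite index subgroup of $\Gamma$ fixes $Z$, and the differentials of its elements at $Z$ commute.*

*Proof.* The kernel is generated by the incidence vectors of the punctures and by $(1,\dots,1)$ [BL, Section 2]. The product around a puncture is $1$, since the local monodromy is trivial. For the one-vertex triangulation, let $y_0,y_a,y_b,y_c$ be the orbit of the chosen point. The three coordinates are
$$\frac{(y_0-y_a)(y_c-y_b)}{(y_a-y_c)(y_0-y_b)}$$
and its images under cyclic permutation of $a,b,c$. Their product is $1$. In general, $Z_e$ is minus the product of the ratios of sides at the two corners opposite $e$, and the three corner ratios of a triangle have product $-1$. Each subdivision therefore changes the sign of $\prod Z_e$. There are $9n-1$ subdivisions, which is even.

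The framed local system has finite orbit, because its monodromy is finite. Its stabilizer acts trivially, up to finite index, on the variations of the chosen points. The remaining tangent directions form $H^1(\tilde S;\mathfrak{sl}_2)$. The adjoint representation is a sum of three nontrivial characters, so its cohomology on the closed torus vanishes. Hence $H^1(\tilde S;\mathfrak{sl}_2)$ embeds, by restriction to the punctures, in a sum of copies of $\mathfrak{sl}_2$ on which a finite index subgroup acts trivially. Linear maps which are trivial on a given subspace and on the quotient commute with each other. ∎

Let $\mathsf B=\sum\mathbb Zb_e$. The set $\mathcal X$ is a finite union of cosets of $\mathsf B$, which mapping classes permute. From now on we shrink $\Gamma$ so that it preserves each coset and satisfies Lemma 2.3.

**Proposition 2.4.** *Given $\sigma$, a finite subset of $\Gamma$ and $\epsilon>0$, there are unit vectors $\xi_q\in\mathcal H_\sigma\otimes\overline{\mathcal H_\sigma}$, continuous in $q$ near $1$, which this subset moves by less than $\epsilon$.*

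*Proof.* Put $\hbar=-\log q$ and $W=\mathsf B\otimes\mathbb R$, and choose $x_0\in\mathcal X_\sigma$. By Lemma 2.3, the vector $a=\log|Z|$ lies in $W$, and there is a character $\chi$ of $\mathsf B$ with $\chi(-b_e)=Z_e/|Z_e|$. For a Schwartz function $F$ on $W$, define a vector supported on $x_0+\mathsf B$ by
$$(P_ZF)(x_0+b)=\hbar^{\dim W/4}\chi(b)F\big(\sqrt\hbar\,(b-a/\hbar)\big).$$
The map $P_Z$ is asymptotically isometric as $\hbar\to0$. On these vectors, $\hbar x_e+i\arg S_e$ behaves as $\log Z_e+\sqrt\hbar\,\zeta_e$. Here $\operatorname{Re}\zeta_e$ is the $e$-th coordinate on $W$, and $\operatorname{Im}\zeta_e=i\partial_{b_e}$. These operators satisfy $[\zeta_f,\zeta_e]=2\varepsilon_{ef}$ and $[\zeta_f,\zeta_e^*]=0$.

Consider a flip between straight triangulations. Since $Z_e$ is not real, comparison of sums with integrals gives
$$\sum_{k\geq0}\log(1+q^{2k+1}Z_ee^\delta)=\text{const}+\frac{\delta\log(1+Z_e)}{2\hbar}+\frac{\alpha\delta^2}{4\hbar}+O\Big(|\delta|+\frac{|\delta|^3}\hbar\Big),\qquad\alpha=\frac{Z_e}{1+Z_e}.$$
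The operator $\varphi_e$ is the exponential of $2i$ times the imaginary part of this expression, where $\delta$ is of order $\sqrt\hbar$ on our vectors. The error term is thus negligible.

The linear term multiplies $\chi$ by $e^{ix_e\arg(1+Z_e)}$ and translates by $b_e\log|1+Z_e|/\hbar$. Rounding this translation to a lattice vector costs $o(1)$. So the linear term, followed by $\mathrm{Lin}_e$, replaces $Z$ by its image under the flip. The quadratic term tends to the unitary operator $\exp((\alpha\zeta_e^2-\bar\alpha\zeta_e^{*2})/4)$. This operator preserves Schwartz functions and conjugates $\zeta_f$ to $\zeta_f+\alpha\varepsilon_{ef}\zeta_e$, which is the differential of the flip.

Composing flips, we obtain, for $g\in\Gamma$,
$$U_q(g)P_ZF=c_{g,q}\,P_ZM_gF+o(1),\qquad|c_{g,q}|=1,$$
where the unitary operator $M_g$ on $L^2(W)$ implements the differential of $g$. By irreducibility of the Schrödinger representation, this determines $M_g$ up to a scalar. Hence $M\otimes\overline M$ is a representation factoring through an abelian group.

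This representation has almost invariant vectors. Indeed, average a rank one projection over a Følner set and take the square root, using the Powers–Størmer inequality. Approximate such a vector by a finite sum of tensors of Schwartz functions, apply $P_Z\otimes\overline{P_Z}$, and normalize. ∎

## 3. Dehn twists

Lemma 2.2 loses a constant at each flip. The purpose of this section is to treat an arbitrary power of a Dehn twist as a single step.

### 3.1. The annulus

An annulus with one marked point on each boundary component has two interior edges, with $\varepsilon_{12}=2$. Its Dehn twist is a single flip. On $\ell^2(\mathbb Z^2)$ it acts by $T=V\kappa$, where
$$V(x_1,x_2)=(x_2+2[x_1]_+,-x_1).$$
Put $u=x_1+x_2$ and $v=x_2-x_1$. The number of strands crossing the annulus is $m=\max(|u|,v)$. Their twisting is $t=x_1$ if $u\geq0$ or $x_2\geq0$, and $t=x_2-m$ otherwise. Then
$$V(m,t)=(m,t+m),\qquad|t|\leq|x_1|+2m.$$

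Translation by $jb_1$ changes $m$ by at most $2|j|$, and $t$ by at most $2|x_1|+4|j|$. Write $\ell^2(w)=\{\psi:w\psi\in\ell^2\}$. By (3), $\kappa^{\pm1}$ is bounded on $\ell^2(q^{-\theta m/2})$ for $|\theta|\leq\frac12$, and on $\ell^2(e^{am+bt})$ for small $a,b$.

Let $A$ be $q^{-u/2}$ times translation by $(-1,1)$, and let $B$ be $q^{-v/2}$ times translation by $(-1,-1)$. The quantized trace of the core curve is
$$L=A+A^{-1}+B,\qquad\operatorname{Dom}L=\{\psi\in\ell^2:L\psi\in\ell^2\}.$$
By (4), we have the equalities of matrices
$$T(A+B)=AT,\qquad T^{-1}(A^{-1}+B)=A^{-1}T^{-1},\qquad TL=LT.\tag{5}$$

**Lemma 3.1.** *The operator $L$ is normal, commutes with $T$, and has no eigenvalue. For $0\leq\theta\leq\frac12$, the domain of $|L|^\theta$ is $\ell^2(q^{-\theta m/2})$.*

*Proof.* Let $P_+$ and $P_-$ be the projections onto $u\geq0$ and $u<0$. Let $\psi^0$ be the part of $\psi$ on $u\in\{0,1\}$. Since $A$ preserves $u$ and $B$ lowers it by $2$,
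$$P_\pm L\psi=(A^{\pm1}+B)P_\pm\psi+A^{\mp1}P_\pm\psi\mp B\psi^0.$$
The operators $A^{\mp1}P_\pm$ are bounded. Restricting $L\psi$ to $u\in\{-2,-1\}$ gives $\|B\psi^0\|\leq\|L\psi\|+C\|\psi\|$. Also $B\psi^0=P_-(A+B)P_+\psi$. Hence the graph norm of $L$ is equivalent to
$$\|\psi\|+\sum_\pm\|(A^{\pm1}+B)P_\pm\psi\|.\tag{6}$$

Each operator in (6) is a direct sum over half-lines parallel to a coordinate axis. On one half-line it is a multiple of
$$(f_j)_{j\geq0}\longmapsto(F_j+\alpha F_{j-1})_{j\geq0},\qquad F_j=q^{-j}f_j,\quad F_{-1}=0,\quad\alpha\in q^{\mathbb Z}.$$
If $\alpha\neq1$ and both $f$ and its image are square summable, then so is $F$. Indeed, for $\alpha>1$ the homogeneous solution $f_j=(-\alpha q)^j$ is not square summable. If $\alpha=1$, the norm of the image controls $\|f\|$, and finitely supported sequences have dense image. In all cases, finitely supported vectors form a core. As $L$ commutes with its formal adjoint, it is normal. By (5) it commutes with $T$.

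By (5) and (6), $T^{\pm1}P_\pm$ maps $\operatorname{Dom}L$ boundedly to $\ell^2(q^{-[\pm u]_+/2})$. By interpolation, it maps $\operatorname{Dom}|L|^\theta$ to $\ell^2(q^{-\theta[\pm u]_+/2})$. Now apply $T^{\mp1}$, using (3) and the equality $\pm u\circ V^{\pm1}=m$ on the support of $P_\pm$. This gives $\operatorname{Dom}|L|^\theta\subset\ell^2(q^{-\theta m/2})$. The reverse inclusion follows by interpolation from $\|L\psi\|\leq3\|q^{-m/2}\psi\|$.

Finally, suppose that $L\psi=\ell\psi$ with $\psi\neq0$, so that also $L^*\psi=\bar\ell\psi$. We may assume that $u$ has constant parity on the support of $\psi$. For each $u$, form the series $\sum\psi(x)z^{v/2}$ over the corresponding line. Regard these series as one function $\Psi$ of the pair $(a,b)=(q^{-u/2}z,q^{u/2}z)$. A possible factor $z^{1/2}$ plays no role. The two eigenvalue equations read
$$\Psi(a/q^2,b)=(\ell-a-a^{-1})\Psi(a,b),\qquad\Psi(a,b/q^2)=(\bar\ell-b-b^{-1})\Psi(a,b).$$
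They extend $\Psi$ holomorphically to $|z|>1$ and meromorphically to $z\neq0$. Since $\Psi$ is square integrable on $|z|=1$, it has no pole where $|ab|\geq1$.

Write $\ell=\alpha+\alpha^{-1}$ with $|\alpha|\geq1$, and put
$$\Theta_\alpha(a)=\prod_{k\geq1}(1-q^{2k}a\alpha)(1-q^{2k}a/\alpha),\qquad\Xi=\frac{\Psi}{\Theta_\alpha(a)\Theta_{\bar\alpha}(b)}.$$
The two shifts multiply $\Xi$ by $-1/a$ and $-1/b$. So its divisor is invariant under both shifts, and it has at least two poles in each period annulus in $z$.

Shift until $b$ is very small and $|ab|\geq1$. The poles of $\Xi$ must then be cancelled by zeros of $\Theta_\alpha(a)$. They are therefore exactly the two classes $a\in\alpha^{\pm1}q^{2\mathbb Z}$, counted with multiplicity. By symmetry they are also the classes $b\in\bar\alpha^{\pm1}q^{2\mathbb Z}$. If the two classes are distinct, $\Xi$ has a pole at $(\alpha,\bar\alpha)$ or at $(\alpha,\bar\alpha^{-1})$, where the denominator does not vanish. If they coincide, $\Xi$ has a double pole at $(\alpha,\bar\alpha^{-1})$, where the denominator has at most a simple zero. Either way $\Psi$ has a pole with $|ab|\geq1$, a contradiction. ∎

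**Lemma 3.2.**

1. *If a bounded operator $Q$ commutes with $|L|$, then $\|[Q,F(m)]\|\leq C\|Q\|\operatorname{Lip}F$.*
2. *If $M\geq1$ and $|F(m,t)-F(m',t')|\leq|m-m'|+|t-t'|/M$, then $\|[V^{-M}T^M,F]\|\leq C$.*
3. *On the subspace where $m$ is odd, put $s=t/m$. There are $\theta,\theta'>0$ such that $\|e^{-\theta s}T^ke^{\theta s}\|\leq Ce^{-\theta'k}$ for $k\geq0$.*

*Proof.* Put $H=(1+|L|^2)^{1/\hbar}$, with $\hbar=-\log q$. By Lemma 3.1 and duality, $\|H^a\psi\|\asymp\|e^{am}\psi\|$ for small complex $a$. So $Q$ is bounded on $\ell^2(e^{\pm am})$ for some $a>0$. Its components which change $m$ by $j$ thus have norm at most $C\|Q\|e^{-a|j|}$. This proves the first assertion.

For small $a$ and $b$, the operator
$$R(a,b)=H^aT^{-1}e^{bt}Te^{-bt}H^{-a-b}=H^a\kappa^{-1}e^{bm}(e^{bt}\kappa e^{-bt})H^{-a-b}$$
is uniformly bounded and holomorphic in $b$, and $R(a,0)=1$. Its norm is therefore at most $1+C|b|$. Since $H$ commutes with $T$, this means that
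$$\|H^ae^{bt}T\psi\|\leq(1+C|b|)\|H^{a+b}e^{bt}\psi\|.$$
Iterating, we find that $V^{-M}T^M$ is bounded on $\ell^2(e^{am+bt/M})$, uniformly in $M$ and in small $a,b$. Divide the $(m,t)$ plane into boxes of size $1\times M$. The blocks of this operator decay exponentially with the distance between the boxes. The function $F$ is within $1$ of a function constant on boxes, so the Schur test proves the second assertion.

For the third, put $T_\theta=e^{-\theta s}Te^{\theta s}=e^{-\theta}Ve^{-\theta s}\kappa e^{\theta s}$. Translation by $jb_1$ changes $s$ by at most $4+2|x_1|$. For fixed $j$ and $x_1$, the change tends to $0$ as $|x_2|\to\infty$. By (3), $T_\theta-e^{-\theta}T$ is compact for small $\theta>0$. So a spectral value of $T_\theta$ of modulus at least $1$ is a pole of finite rank of its resolvent. Comparing matrix entries with those of the resolvent of the unitary operator $T$, we see that it is an eigenvalue of $T$ of finite multiplicity. Then $L$ would have an eigenvector. Hence the spectral radius of $T_\theta$ is less than $1$. ∎

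### 3.2. Twists on the surface

Let $c$ be a component of the preimage of a curve of $S$, with Dehn–Thurston coordinates $(m,t)$ and elementary twist $\tau$. Call a triangulation *standard* for $c$ if it contains two loops, based at distinct punctures, which bound an annulus with core $c$.

Flips in this annulus change only $x_1$, $x_2$ and the coordinates of the two loops, together with that of the enclosed edge when a loop bounds a self-folded triangle. The latter coordinates are determined by the others and by the fluxes. So $\mathcal X$ splits into *blocks*, each identified with one parity class of $u$ in $\mathbb Z^2$. On a block, $\tau$ adds $1$ to the coordinate $t$ of Section 3.1, which differs from the Dehn–Thurston coordinate by $O(m)$.

The operator $U(T_c)$ is thus conjugate, by some $J$, to a sum of copies of $T$. We define $L_c$ from $L$ by the same conjugation. We also put $\Phi_c=[|t|-C_0m]_+$, where $C_0$ is a sufficiently large constant.

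**Proposition 3.3.** *Let $F$ be a bounded function on $\mathcal X$.*

1. *If $F\circ\tau=F$ and $Q$ is a bounded function of $U(T_c)$ or of $L_c$, then $\|[Q,F]\|\leq C\|Q\|\operatorname{Lip}F$.*
2. *If $F$ and $F\circ T_c^{-M}$ are $\Lambda$-Lipschitz and $|F\circ\tau-F|\leq\Lambda/|M|$, then*
$$\|U(T_c)^MFU(T_c)^{-M}-F\circ T_c^{-M}\|\leq C\Lambda.$$
3. *On the subspace where $m$ is odd, vectors of norm at most $1$ satisfy*
$$|\langle U(T_c)^M\psi,\psi'\rangle|\leq C(1+\|\Phi_c\psi\|+\|\Phi_c\psi'\|)/|M|.$$
4. *Fix $R$. As the diameter of $I\subset\mathbb C$ tends to $0$, so does $\|1_I(L_c)1_{\Phi_c+m\leq R}\|$. So does $\|1_I(U(T_c))1_{\Phi_c\leq R}\|$ on the subspace where $m$ is odd.*
5. *If $c$ is separating, then $L_c$ commutes with $U(f)$ for every pure mapping class $f$ preserving $c$.*

*Proof.* By Lemma 2.2, it suffices to prove the first four assertions in a standard triangulation. The first two follow from Lemma 3.2.

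For the third, discard the parts of the two vectors where $\Phi_c>\delta|M|$. On what remains, $|s|\leq C+\delta|M|$. Lemma 3.2(3) bounds the remaining coefficient by $Ce^{(2\theta\delta-\theta')|M|}$, and we take $\delta$ small.

The same estimate shows that the spectral measure of $T$, compressed to $|s|\leq R$, has summable Fourier coefficients. It therefore has bounded density. For $L$, the set $\{\Phi_c+m\leq R\}$ lies in a fixed finite subset of each block, and the spectral measure has no atoms. This proves the fourth assertion.

For the fifth, consider triangulations $\Delta$ in which $c$ crosses each edge at most once. Define $L_\Delta$ by replacing each monomial of the trace polynomial with the corresponding $X_\gamma$. For a flip between two such triangulations, all exponents satisfy $|\gamma(b_e)|\leq1$. By (4) and the invariance of the classical trace, the flip intertwines the matrices $L_\Delta$ and $L_{\Delta'}$. By (3) it is bounded on $\ell^2(q^{\pm m/4})$, while $L_\Delta$ maps $\ell^2(q^{-m/4})$ boundedly to $\ell^2(q^{m/4})$. Since $\operatorname{Dom}L\subset\ell^2(q^{-m/4})$, a path of such flips between standard triangulations intertwines the two normal operators.

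It remains to join a standard $\Delta$ to $f\Delta$ by such a path. Standard triangulations with the same loops are joined by flips of the other edges. A loop is specified by an arc from $c$ to a puncture. Replacing this arc by a disjoint arc to another puncture takes three flips, in an annulus with three marked points. On a side of $c$ with at least three punctures, such replacements connect all arcs [HW, Proposition 7.2]. On a side with two punctures, $f$ already preserves the loop. ∎

## 4. Vanishing of the coefficients

We first show that the representations propagate intersection numbers with a controlled error. We then treat the two cases of Proposition 1.5. For a system or a lamination $\mu$ on $S$, let $i_\mu(x)$ be the intersection number of $x\in\mathcal X$ with the preimage of $\mu$.

### 4.1. Confinement

**Proposition 4.1.** *For all $g\in\Gamma$ and $R>0$,*
$$\|U(g)\min(R,i_\beta)U(g)^{-1}-\min(R,i_{g\beta})\|\leq C\|g\beta\|.$$

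*Proof.* We claim that there is $C$ with the following property. Whenever $\|g\beta\|\geq C$, some $f\in\Gamma$ satisfies $\|fg\beta\|\leq\frac12\|g\beta\|$ and, for all $R$,
$$\|U(f)\min(R,i_{g\beta})U(f)^{-1}-\min(R,i_{fg\beta})\|\leq C\|g\beta\|.$$
Otherwise, take counterexamples $g_k$ for $C=k$, and assume that $g_k\beta/\|g_k\beta\|$ converges. By Lemma 1.3, a fixed element $h$ followed by multitwists along a fixed multicurve eventually halves the norm. Apply Lemma 2.2 to $h$. Apply Proposition 3.3(2) to each lifted twist, whose hypotheses hold with $\Lambda=C\|g_k\beta\|$ by (1) and the bound on the exponents. This gives a contradiction.

Iterating the claim brings $g$ into a finite set, where Lemma 2.2 applies. The errors form a geometric series. ∎

We say that $\psi$ is *$K$-confined by $\mu$* if
$$\|i_{h\mu}U(h)\psi\|\leq K\|h\mu\|\quad\text{for all }h\in\Gamma.$$
This condition is unchanged by rescaling $\mu$, or by replacing $(\psi,\mu)$ with $(U(g)\psi,g\mu)$. By Proposition 4.1, every finitely supported vector $\xi$ is confined by $\beta$. If $g_k\beta/\|g_k\beta\|\to\lambda$, then every weak limit point of $U(g_k)\xi$ is confined by $\lambda$, by Fatou's lemma.

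### 4.2. Long twists

Fix a pants decomposition of $S$ and a component $c$ of the preimage of $c_1$. As $c$ has punctures on both sides, we can choose $\sigma$ with $\sigma(c)=1$.

**Lemma 4.2.** *If $\psi^\pm\in\mathcal H_\sigma$ have norm at most $1$ and are $K$-confined by systems $\mu^\pm$, then*
$$|\langle\psi^+,\psi^-\rangle|\leq C(K+1)\,\vartheta(\mu^+,\mu^-).$$

*Proof.* Choose multitwists $f^\pm\in\Gamma$ which make all slopes of $\mu^\pm$ bounded. By (1), (2) and confinement,
$$\|\Phi_cU(f^\pm)\psi^\pm\|\leq CK\sum_jm_j(\mu^\pm)/m_1(\mu^\pm).$$
The lift of $f^+(f^-)^{-1}$ is the product of $T_c^M$ and of twists along curves disjoint from $c$. Here $|M|$ is comparable to $|s_1(\mu^+)-s_1(\mu^-)|$ when the latter is large, which is the only case to consider. By Proposition 3.3(1), applied to truncations of $\Phi_c$, the other twists increase the displayed bound by at most $C$. We conclude by Proposition 3.3(3). ∎

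### 4.3. Subsurfaces

**Proposition 4.3.** *In case (b) of Proposition 1.5, there is $\sigma$ such that, for all but countably many $q$, no nonzero $\eta\in\mathcal H_\sigma$ is confined by $\lambda$.*

*Proof.* Let $\tilde Y$ be a component of the preimage of $Y$. In this proof, $c_1,\dots,c_r$ denote its boundary curves, $\tilde\mu^\pm$ denote the preimages of $\mu_Y^\pm$ in $\tilde Y$, and $|x|=|x|_{\tilde Y}$.

Every complementary region of $\tilde Y$ contains a puncture. So the only possible relation between the $c_j$ modulo $2$ is that their sum vanishes. It occurs only if $\tilde Y$ has no punctures, and then some $c_j$ is separating. We can thus choose $\sigma$ to be odd on all the $c_j$, except possibly on one separating curve, and odd on at least one boundary curve or puncture of $\tilde Y$.

We work on the part of $\mathcal X$ with these fluxes and these boundary parities. There $|x|$ is bounded away from $0$. Put $N_j=U(T_{c_j})$ if $\sigma(c_j)=1$, and $N_j=L_{c_j}$ otherwise. Each $N_j$ commutes with the stabilizer of $c_j$, so the $N_j$ commute with each other.

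We take $q$ in a fixed interval $(0,q_0]$ with $q_0<1$. Let $\eta$ be confined by $\lambda$, and put $\eta_k=U(h_k)\eta$. We call a function $F$ *tight* for a sequence of vectors $(\psi_k)$ if $\sup_k\|1_{F>R}\psi_k\|\to0$ as $R\to\infty$.

**Step 1: an operator which almost annihilates the $\eta_k$.** For any $g_k\in\Gamma$ and $R>0$, we have
$$\limsup_k\|\min(R,i_{g_k\mu_k^\pm})U(g_k)\eta_k\|\leq C\limsup_k\|g_k\mu_k^\pm\|.\tag{7}$$
For the sign $+$ this is confinement. For the sign $-$, use Proposition 4.1, the fact that $\omega_k\to\infty$, and a finitely supported approximation of $\eta$. By Lemma 1.2, $|x|$ and all the $m_j$ are tight for $(\eta_k)$.

The functions $F_l^\pm=i(\cdot,f_{\pm l}\tilde\mu^\pm)$ are $Ce^{-l}$-Lipschitz. By Lemma 2.2, the limits
$$G^\pm=\lim_{l\to\infty}U(f_{\pm l})^{-1}\min(1,F_l^\pm/R_0)\,U(f_{\pm l})\tag{8}$$
exist in norm and are within $C/R_0$ of $\min(1,F_0^\pm/R_0)$. Fix $R_0$, depending only on $q_0$, so large that $G=G^++G^-$ satisfies
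$$G\geq\tfrac12-1_{|x|\leq R_0}.\tag{9}$$
By Proposition 3.3(1), $G$ commutes with the $N_j$.

We show that $G^+\eta_k\to0$; the argument for $G^-$ is the same. Let $\epsilon>0$. By Lemma 1.3 there is $h\in\Gamma$, supported outside $Y$, such that for every large $l$ there are multitwists $d_k$ along the closed leaves of $\mu^+$ with
$$\limsup_k\|d_khf_l\mu_k^+\|\leq\epsilon.$$
Lemma 1.2 gives
$$i_{d_khf_l\mu_k^+}(x)\geq\big[F_l^+(x)-\epsilon_k|f_l^{-1}x|\big]_+.$$
The right-hand side has Lipschitz constant at most $Ce^{-l}+o(1)$. It is invariant under $h$ and under the elementary twists along the curves of $d_k$. By Lemma 2.2 and Proposition 3.3(1), its truncation commutes with $U(d_kh)$ up to $C_he^{-l}+o(1)$. Then (7) and tightness give
$$\limsup_k\|\min(R_0,F_l^+)U(f_l)\eta_k\|\leq C\epsilon+C_he^{-l}.$$
Letting $l\to\infty$ and then $\epsilon\to0$ proves the assertion. Thus $G\eta_k\to0$.

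**Step 2: the symbol of $G$.** In (8), we may replace the lift of $f_l$ by its factor supported in $\tilde Y$. Indeed, the other factor has length $O(l)$ and fixes $F_l^\pm$, so it contributes $O(le^{-l})$.

We are free to choose the base triangulation. Let it contain loops outside $\tilde Y$, parallel to the $c_j$ and based at distinct punctures. Mapping classes supported in $\tilde Y$ are products of flips in the region bounded by these loops. As in Section 3.2, these flips act on blocks described by the coordinates of the edges in this region, by formulas involving only these coordinates. We may therefore regard $G$ as acting on the set $\mathcal Y$ of these coordinate vectors. They describe laminations of the region, so $\{|x|\leq R_0\}$ is finite in $\mathcal Y$ modulo the elementary twists $\tau_j$.

Consider any triangulation, and suppose that $|t_j|$ is large compared with $m_j$. Increasing $|t_j|$ by one then inserts a period of the cutting sequence of $c_j$. In shear coordinates, this is translation by the vector $c_j$. The Dehn twist is $x\mapsto x+u_jc_j$, where $u_j=\operatorname{sign}(t_j)m_j$. This map preserves the bivector $\varepsilon$, so the vector $(du_j(b_e))_e$ is proportional to $c_j$.

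Now let all the $|t_j|$ tend to infinity, with the $m_j$ bounded. For the flip of an edge $e$ there are two cases.

- Some $c_j$ has nonzero $e$-th coordinate. The leaves of a lamination all contribute to $x_e$ with the same sign, so $|x_e|\to\infty$. By (3), $\kappa\to1$.
- All $c_j$ have zero $e$-th coordinate. Then $S_e$ preserves the $u_j$, and $\kappa$ commutes with the translations by the $c_j$.

So every flip is uniformly asymptotic to an operator which preserves $u=(u_j)$ and commutes with these translations.

Let $\mathcal Y_u$ be the set of points of $\mathcal Y$ with given $u$ and all $|t_j|$ large, modulo the translations. After Fourier transform, each $U(f)$ with $f$ supported in $\tilde Y$ has a unitary symbol on $\ell^2(\mathcal Y_u)$, depending on $(q,z)\in[0,q_0]\times\mathbb T^r$. By (3), and because $f$ changes $t_j$ by $O(m_j)$, this symbol is holomorphic in a neighbourhood of that set.

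In a small enough neighbourhood, the symbols of the finitely many increments $(f_{l+1}f_l^{-1})^{\pm1}$ have norm at most $e^{1/4}$. Consecutive terms of (8) then have symbols differing by $O(e^{-l/2})$. So $G$ has a holomorphic symbol $G_u(q,z)$.

By (9), $G_u$ is invertible for all but finitely many $u$, and $G_u+P$ is always invertible, where $P=1_{|x|\leq R_0}$ has finite rank. Hence $G_u$ is invertible exactly where the holomorphic function
$$\delta_u(q,z)=\det\big(1-P(G_u+P)^{-1}P\big)$$
does not vanish. At $q=0$, the operator $G$ is a function bounded away from $0$, so $\delta_u(0,z)\neq0$. We exclude the finitely many $q\in[0,q_0]$ for which some $\delta_u(q,\cdot)$ vanishes identically. This set does not depend on $\eta$.

By Section 3.1, the symbol of $N_j$ is $z_j^{u_j}$ if $\sigma(c_j)=1$, and $q^{-u_j/2}z_j^{-1}+q^{u_j/2}z_j$ otherwise. Together these define a map $\pi_u:\mathbb T^r\to\mathbb C^r$ which is finite-to-one in each coordinate. Put
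$$\Sigma=\bigcup_u\pi_u\{z:\delta_u(q,z)=0\}.$$
This is a finite union of compact sets.

The $m_j$ are tight. So, along a subsequence, the joint spectral measures of $(N_1,\dots,N_r)$ in the vectors $\eta_k$ converge to a measure $\nu$ of mass $\|\eta\|^2$. We shall prove that $\nu$ is supported in $\Sigma$ and that $\nu(\Sigma)=0$.

**Step 3: $\nu$ is supported in $\Sigma$.** Let $p\in\operatorname{supp}\nu$. Apply to $\eta_k$ the spectral projection onto a small polydisc around $p$, and normalize. The resulting vectors are still asymptotically annihilated by $G$. The $m_j$ remain tight for them, by Proposition 3.3(1).

The spectral measure of $N_j$ has no atoms, so some unitary function $Q$ of $N_j$ satisfies $Q^a\to0$ weakly as $a\to\infty$. If $\Omega$ is a finite subset of the annulus model, the averages of $Q^{-a}1_\Omega Q^a$ tend to $0$ in norm. Thus, for any given vector, a suitable power of $Q$ moves almost all of its mass outside $\Omega$.

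Do this for $j=1,\dots,r$ in turn. By Proposition 3.3(1), each operation preserves the tightness of all the $m_i$, and keeps the other $|t_i|$ large if they already are. We obtain unit vectors, almost supported where the $m_j$ are bounded and all $|t_j|$ are arbitrarily large, on which $G$ and the $N_j-p_j$ are arbitrarily small. By Step 2, the same holds for their symbols. By continuity of the symbols and compactness of $\mathbb T^r$, it follows that $p\in\Sigma$.

**Step 4: $\nu(\Sigma)=0$.** We claim that, for some $j$, the conditional measures of $\nu$ on the $j$-th coordinate, given the others, have no atoms.

Apply Corollary 1.4 to the image in $S$ of $c_1\cup\dots\cup c_r$. Along a subsequence, we get an index $j$ and elements $g_k\in\Gamma$ preserving all the $c_i$, such that $\|g_kh_k\beta\|$ is at most $C$ times the intersection number of $g_kh_k\beta$ with the image of $c_j$. The vectors $\psi_k=U(g_k)\eta_k$ have the same spectral measures as the $\eta_k$.

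By (1), (2) and Proposition 4.1, $\Phi_{c_j}$ is tight for $(\psi_k)$. If $N_j=L_{c_j}$, then $m_j$ is also tight, by Lemma 3.1, because the spectral measures of $L_{c_j}$ are tight. Let $\Phi$ be $\Phi_{c_j}+m_j$ in that case, and $\Phi_{c_j}$ otherwise.

Average the operator $[1-\Phi/R]_+$ under conjugation by the unitary functions of each $N_i$ with $i\neq j$, using invariant means on these abelian groups. The result $Q_R$ commutes with these $N_i$. By Proposition 3.3(1), it differs from $[1-\Phi/R]_+$ by at most $C/R$. Hence $\sup_k\|Q_R\psi_k-\psi_k\|\to0$ as $R\to\infty$.

For fixed $R$, Proposition 3.3(4) gives $\|1_I(N_j)Q_R\|^2\leq\epsilon(\operatorname{diam}I)$, where $\epsilon(d)\to0$ as $d\to0$. For every spectral projection $P'$ of the other $N_i$, we obtain
$$\|1_I(N_j)P'Q_R\psi_k\|^2\leq\epsilon(\operatorname{diam}I)\,\|P'\psi_k\|^2.$$
So any limit of the spectral measures of the $Q_R\psi_k$ has conditional measures without atoms. These limits tend to $\nu$ in total variation as $R\to\infty$, which proves the claim.

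The same argument applies to the marginal of $\nu$ on any subset of the coordinates, since the $g_k$ then need only preserve the corresponding curves. Now the zero set of a nonzero analytic function on $\mathbb T^r$ has finite fibres in the $j$-th direction, except over a proper analytic subset of $\mathbb T^{r-1}$. By Fubini's theorem and induction on the number of coordinates, $\nu(\Sigma)=0$.

Steps 3 and 4 give $\nu=0$, and so $\eta=0$. When $r=0$, Step 2 already shows that $G$ is invertible, with the same conclusion. Letting $q_0\to1$ along a sequence finishes the proof. ∎

### 4.4. The main results

**Theorem 4.4.** *Every sequence tending to infinity in $\Gamma$ has a subsequence $(g_k)$ such that, for some $\sigma$ and all but countably many $q$, we have $U_q(g_k)\to0$ weakly on $\mathcal H_\sigma$.*

*Proof.* Pass to a subsequence with $g_k\beta/\|g_k\beta\|\to\lambda$. It suffices to consider finitely supported unit vectors $\xi,\xi'\in\mathcal H_\sigma$, where $\sigma$ is chosen as follows.

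Suppose that $\lambda$ has a closed leaf $c_1$, of weight $w$. Complete its closed leaves to a pants decomposition, and choose $\sigma$ as in Section 4.2. Given $\epsilon>0$, Lemma 1.3 provides $h$ fixing the closed leaves, with $\sum_jm_j(h\lambda)\leq\epsilon$. The systems $\mu_k=hg_k\beta/\|g_k\beta\|$ satisfy $m_1(\mu_k)\to0$ and $m_1(\mu_k)|s_1(\mu_k)|\to w$. Hence $\limsup\vartheta(\mu_k,h\beta)\leq\epsilon/w$. Lemma 4.2, applied to $U(hg_k)\xi$ and $U(h)\xi'$, gives
$$\limsup_k|\langle U(g_k)\xi,\xi'\rangle|\leq C\epsilon,$$
with $C$ independent of $\epsilon$.

Suppose that $\lambda$ has no closed leaf. Every weak limit point $\eta$ of $U(g_k)\xi$ is confined by $\lambda$. In case (a) of Proposition 1.5, choose $\sigma$ as in Section 4.2. Lemma 4.2, applied to $U(h_k)\eta$ and $U(h_k)\xi'$, gives $\langle\eta,\xi'\rangle=0$. In case (b), apply Proposition 4.3. ∎

*Proof of Theorem A.* Fix a finite subset of $\Gamma$. By Proposition 2.4, there are an interval $I\subset(0,1)$ and continuous families of unit vectors $\xi_q^\sigma$, for $q\in I$, such that the positive definite function
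$$\phi(g)=\prod_\sigma\frac1{|I|}\int_I\big\langle(U_q\otimes\overline{U_q})(g)\,\xi_q^\sigma,\xi_q^\sigma\big\rangle\,dq$$
is as close to $1$ as we wish on this subset. By Theorem 4.4 and dominated convergence, every sequence tending to infinity has a subsequence along which one factor tends to $0$. So $\phi$ vanishes at infinity, and $\Gamma$ has the Haagerup property. This proves the theorem for an odd number $n\geq3$ of punctures.

The mapping class group of a genus one surface with boundary embeds in one of these groups, by gluing to each boundary component a disc with at least two punctures. Finally, consider a torus with any positive number of punctures. Replacing one puncture by a boundary component gives a central extension of its pure mapping class group, which is pulled back from $\mathbf B_3\to SL_2(\mathbb Z)$. Since $SL_2(\mathbb Z)$ is virtually free, this extension splits over a finite index subgroup, and the case with boundary applies. The mapping class group of the closed torus is itself virtually free. ∎

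**Remark 4.5.** The proof of Proposition 2.4 uses a local system on the closed surface with vanishing adjoint cohomology. The Euler characteristic forbids this in genus at least two, so that proof does not extend to higher genus.
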